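\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\bu{{\bf u}}
\def\bv{{\bf v}}
\def\head#1{\medskip\noindent{\underline{\it #1}.}}
\def\prf{\noindent{\underline{\it Proof}}. }
\def\qed{\hfill$\square$\medskip}
\begin{document}

\begin{center}
{\Large\bf Determinant formulae for the general solution\\[2mm]
of the elliptic Painlev\'e equation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip6mm

\noindent{\bf Abstract.}
The general solution of the elliptic Painlev\'e equation, and of its Garnier extension in any number of variables, is expressed by Fredholm determinants. These are convergent series of elliptic hypergeometric integrals. The formula holds for all non-resonant parameters and almost all initial values. The constants of integration are given by the same formula with the two bases exchanged.

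\section{Introduction}

Noumi, Tsujimoto and Yamada \cite{NTY} derived the elliptic Painlev\'e equation \cite{Sakai}, a Lax pair, and determinant formulae for solutions from one interpolation problem. Yamada \cite{Y} extended the equation and the Lax pair to an elliptic Garnier system of dimension $2N-4$, where $N=3$ is the Painlev\'e case. The solutions found in this way, like those of \cite{KMNOY,R1}, are hypergeometric and exist only for special parameters. Formulae for general solutions are known for Painlev\'e VI and for some $q$-Painlev\'e equations (e.g.\ \cite{GL,JNS,G,DR}). In the elliptic case, $\tau$-functions built from gauge theory have been proposed \cite{KW}, but we know of no proved formula for the general solution.

Here we prove such a formula for every $N\ge3$. We replace the interpolation problem by a boundary problem on an annulus, which contains $2N-4$ free constants. As a result, the solution of the system (\ref{E1}), (\ref{E2}) is given by the Casorati determinants (\ref{GH}) of the functions (\ref{yphi}), (\ref{series}). Theorem \ref{main} shows that this solves the initial value problem for all parameters satisfying the explicit condition (\ref{nonres}) and all initial values outside a set of measure zero. We make no claim for that exceptional set.

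The use of Casorati determinants is taken from \cite{NTY,Y}. That the monodromy of an elliptic $q$-difference equation with nome $p$ is a $p$-difference equation with nome $q$ is due to Etingof \cite{E} and Rains \cite{R1}, and \cite{R1} treats the triangular case by multiple integrals. Rains \cite{R2} also proved that this correspondence induces biholomorphic maps of moduli spaces. Thus the existence of a Riemann--Hilbert correspondence is not new; our contribution is its explicit solution. We prove directly the part of the correspondence that we need, using a Lax matrix of the kind studied in \cite{OR}. The passage from two triangular jumps to a Fredholm determinant is a familiar device (e.g.\ \cite{BC}).

Section \ref{s2} formulates the problem. Section \ref{s3} gives the contiguity relations for its solutions, and section \ref{s4} deduces the Painlev\'e and Garnier equations from them. The problem is solved by Fredholm determinants in section \ref{s5}. In section \ref{s6} we show that almost every solution is obtained.

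\section{The monodromy problem}\label{s2}

\head{Notations}
Let $0<|p|,|q|<1$, with $p^jq^k\ne1$ for $(j,k)\ne(0,0)$. Fix $p^{1/2},q^{1/2}$ and put $\Lambda=p^\Z q^\Z$. We write $1/qz$ for $(qz)^{-1}$, and
\[
\vartheta_p(z)=\prod_{j\ge0}(1-p^jz)(1-p^{j+1}/z),\qquad
\Gamma(z)=\prod_{j,k\ge0}\frac{1-p^{j+1}q^{k+1}/z}{1-p^jq^kz}.
\]
Thus $\vartheta_p(pz)=\vartheta_p(1/z)=-z^{-1}\vartheta_p(z)$, $\Gamma(qz)=\vartheta_p(z)\Gamma(z)$ and $\Gamma(pz)=\vartheta_q(z)\Gamma(z)$.

Let $\Theta_p(d,\lambda)$ be the space of holomorphic functions on $\C^*$ with $h(pz)=\lambda z^{-d}h(z)$, the $p$-theta functions of degree $d$. Its dimension is $d$ for $d>0$, and $0$ for $d<0$. The congruence $A\equiv A' \pmod h$ means that $(A-A')/h$ is holomorphic on $\C^*$. A function is {\it symmetric} if $h(1/z)=h(z)$. The involutions $\sigma_0(z)=1/z$ and $\sigma_1(z)=1/pz$ generate a group $D$ with $\C^*/D=\P^1$. The sections of $\cO(i)$ on this $\P^1$ are the symmetric functions with $h(pz)=(pz^2)^{-i}h(z)$.

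\head{Parameters}
Nonzero numbers $x_1,\dots,x_r$ are called {\it independent} if $x_ix_j\notin\Lambda$ for all $i,j$ and $x_i/x_j\notin\Lambda$ for $i\ne j$. Fix $N\ge3$, and take $a=(a_1,\dots,a_{2N+2})$ and $c$ with
\begin{equation}\label{bal}
c^2a_1\cdots a_{2N+2}=pq .
\end{equation}
We assume throughout the non-resonance condition
\begin{equation}\label{nonres}
a \text{ is independent},\qquad (-1)^{|I|}c\prod_{i\in I}a_i\notin\Lambda\quad\text{whenever } |I|\equiv N+1 \bmod 2 .
\end{equation}
Put
\[
U(z)=z\prod_i\vartheta_p(a_iz),\qquad W(z)=\prod_i\Gamma(a_iz)\Gamma(a_i/z),\qquad \mu(z)=z^{N+1}/c ,
\]
and let $\Pi(a)=\{(a_ip^jq^k)^{\pm1}: j,k\ge0\}$ be the set of poles of $W$.

A subscript $n$ means that $(a,c)$ is replaced by $(q^{n/2}a,\,q^{-n(N+1)/2}c)$. This preserves (\ref{bal}) and (\ref{nonres}). An asterisk means that $p$ and $q$ are exchanged. Since (\ref{bal}), (\ref{nonres}), $W$ and $\mu$ are unchanged by this exchange, every statement below has a {\it dual} form.

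\head{Lax data}
Let $\cH_p=z^{-1}\vartheta_p(z^2)H^0(\cO(N-2))$ be the space of $H\in\Theta_p(2N,p^{-N})$ with $H(1/z)=-H(z)$. It has dimension $N-1$, and the values at any $N-1$ independent points are coordinates on it. A {\it datum} is a triple $P=(G,H,K)$ with $0\ne G\in\Theta_p(N-1,pc)$, $H,K\in\cH_p$ and
\begin{equation}\label{datum}
H(z)K(q^{1/2}z)\equiv U(z)G(1/z)G(1/qz)\pmod{G(z)} .
\end{equation}
Write $G={\rm const}\cdot z^{-\ell}\prod_{j=1}^{N-1}\vartheta_p(b_jz)$. Replacing $b_1$ by $p^\ell b_1$, one can always take $\ell=0$. The datum is {\it generic} if the list $(a,b)$ is independent. In that case the right side of (\ref{datum}) is nonzero at the zeros of $G$, and $K$ is determined by $G$ and $H$. The phase space is
\[
X=\P(\Theta_p(N-1,pc))\times\P(\cH_p)\cong\P^{N-2}\times\P^{N-2}.
\]
We call $([G],[H])\in X$ generic if $(a,b)$ is independent and $G,H$ have no common zero. These points correspond to generic data modulo $(G,H,K)\sim(sG,stH,st^{-1}K)$. Almost every point of $X$ is generic. (For $N=3$ this uses $c\notin\Lambda$, which is part of (\ref{nonres}).)

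The Lax pair of $P$ is the following system for meromorphic functions $y,y'$ on $\C^*$, where the prime is only a label:
\begin{equation}\label{lax}
\begin{aligned}
L_2:&\quad G(1/z)\,y'(q^{1/2}z)-G(z)\,y'(q^{-1/2}z)=H(z)\,y(z),\\
L_3:&\quad U(z)G(1/qz)\,y(z)-U(1/qz)G(z)\,y(qz)=K(q^{1/2}z)\,y'(q^{1/2}z).
\end{aligned}
\end{equation}
A solution is {\it regular} if $y,y'$ are symmetric, $y$ is holomorphic off $\Pi(a)$, and $y'$ is holomorphic off $\Pi(q^{1/2}a)$. The regular solutions form a vector space $S(P)$.

\head{Shift by a half period}
Define $\hat P$, with parameters $(p^{1/2}a,\,p^{-(N+1)/2}c)$, by
\begin{equation}\label{shift}
\begin{gathered}
\hat G(z)=z^{-1}G(p^{1/2}z),\qquad
\hat H(z)=c\,p^{(N+1)/2}z^NH(p^{1/2}z),\\
\hat K(z)=c\,(pq)^{N/2}z^NK(p^{1/2}z).
\end{gathered}
\end{equation}
We have $\hat U(z)=p^{-1/2}U(p^{1/2}z)$, and quasi-periodicity gives
\[
\begin{array}{ll}
\hat G(p^{1/2}z)=p^{1/2}cz^{-N}G(z),& \hat H(p^{1/2}z)=p^{1/2}cz^{-N}H(z),\\[1mm]
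\hat K(p^{1/2}q^{1/2}z)=cz^{-N}K(q^{1/2}z),\quad& \hat U(p^{1/2}z)=p^{-1/2}q^{-1}\mu(z)^{-2}U(z).
\end{array}
\]
Hence $\hat P$ is a datum, and its Lax pair at the point $z'=p^{1/2}z$ reads
\begin{equation}\label{laxhat}
\begin{aligned}
&\mu(z)G(1/z)\,y'(q^{1/2}z')-G(z)\,y'(q^{-1/2}z')=H(z)\,y(z'),\\
&U(z)G(1/qz)\,y(z')-\mu(z)U(1/qz)G(z)\,y(qz')=\mu(z)K(q^{1/2}z)\,y'(q^{1/2}z').
\end{aligned}
\end{equation}
The shift is invertible, preserves genericity, and is linear on each factor of $X$.

\head{The problem}
Let $P^*=(G^*,H^*,K^*)$ be a dual datum. Applying the dual of (\ref{shift}) $n$ times, we get data $P^*_n$ $(n\in\Z)$ with the parameters of level $n$. The problem is to find
\begin{equation}\label{prob}
(y_n,y_n')\in S(P_n^*)\qquad(n\in\Z).
\end{equation}
The point $([G^*],[H^*])\in X^*$ will supply the $2N-4$ constants of integration.

\section{Contiguity relations}\label{s3}

Given a solution of (\ref{prob}), we form the vectors
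\[
\bu_n(z)=\big(y_n(z),\ y'_n(p^{1/2}z)\big),\qquad
\bv_n(z)=\big(y_{n+1}(q^{1/2}z),\ \mu_n(z)\,y'_{n+1}(p^{1/2}q^{1/2}z)\big)
\]
and the Casorati determinants
\begin{equation}\label{GH}
G_n(z)=\frac{|\bu_n(z),\bv_n(z)|}{W_n(z)G^*_n(z)},\qquad
H_{n+1}(z)=\frac{|\bv_n(z),\bu_{n+1}(q^{-1/2}z)|}{W_n(z)G^*_n(z)} .
\end{equation}

\begin{prop}\label{cont}
We have $G_n\in\Theta_p(N-1,pc_n)$, $H_n\in\cH_p$, and
\begin{gather}
G_n(1/z)\,\bv_n(z)-G_n(z)\,\bu_{n+1}(q^{-1/2}z)=H_{n+1}(z)\,\bu_n(z),\label{C1}\\
U_n(z)G_n(1/qz)\,\bu_n(z)-U_n(1/qz)G_n(z)\,\bv_{n-1}(q^{1/2}z)=q^{-1}H_n(q^{1/2}z)\,\bv_n(z).\label{C2}
\end{gather}
\end{prop}

The first components say that $(y_n,y_{n+1})$ solves (\ref{lax}) for $P_n=(G_n,H_{n+1},q^{-1}H_n)$. The second say that $(y_n',y'_{n+1})$ solves (\ref{laxhat}). We need two lemmas.

\begin{lemma}\label{bracket}
For two solutions $(y,y')$, $(\tilde y,\tilde y')$ of the Lax pair of $P^*$, put
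\[
R(z)=\frac{y(z)\tilde y'(p^{1/2}z)-y'(p^{1/2}z)\tilde y(z)}{W(z)G^*(z)} .
\]
Then $R(pz)=pz^2R(z)$. The reflection $(y(z),y'(z))\mapsto(y(1/z),y'(1/z))$ takes solutions to solutions, and it takes $R(z)$ to $R(1/z)$.
\end{lemma}

\prf
Let $\delta_\pm(z)=y(z)\tilde y'(p^{\pm1/2}z)-y'(p^{\pm1/2}z)\tilde y(z)$. The equations $L_2^*$ and $L_3^*$ give
\[
G^*(1/z)\delta_+(z)=G^*(z)\delta_-(z),\qquad
U^*(z)G^*(1/pz)\delta_+(z)=U^*(1/pz)G^*(z)\delta_-(pz).
\]
Together with $W(pz)/W(z)=U^*(z)/\big(pz^2U^*(1/pz)\big)$, this proves the first claim. Since $H^*,K^*$ are antisymmetric, $L_2^*$ is invariant under $\sigma_0$ and $L_3^*$ under $\sigma_1$. So the reflection preserves solutions. It takes $\delta_+(z)$ to $\delta_-(1/z)=G^*(z)\delta_+(1/z)/G^*(1/z)$.\qed

\begin{lemma}\label{hol}
Let $E\ne0$ be a $q$-theta function, and let $R\neq0$ be meromorphic with $R(pz)/R(z)$ a monomial. If $RWE$ is holomorphic off $\Pi(a)$, then $R$ is holomorphic on $\C^*$.
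\end{lemma}

\prf
By independence, an orbit $zp^\Z$ meets the zeros and poles of at most one factor of $W$, and it meets them in a half-line. It contains only finitely many zeros of $E$. So it contains a point where $WE$ is finite and nonzero. The function $R$ is holomorphic there, and hence on the whole orbit.\qed

\noindent\underline{\it Proof of Proposition \ref{cont}}.
We may take $n=0$. Choose a meromorphic $e\ne0$ with $e(pz)=e(z)/\mu(z)$. By the dual of (\ref{laxhat}), the pair
\[
\big(y_1(q^{1/2}z)/e(z),\ \ y_1'(q^{1/2}z)/e(p^{1/2}z)\big)
\]
solves the Lax pair of $P^*$. Its vector $(y(z),y'(p^{1/2}z))$ is $\bv_0(z)/e(z)$, and the vector of its reflection is $\bu_1(q^{-1/2}z)/e(1/z)$. The solution $(y_0,y_0')$ is its own reflection. Lemma \ref{bracket} therefore gives
\[
\frac{G_0(pz)}{G_0(z)}=\frac{pz^2}{\mu(z)}=pcz^{1-N},\qquad
\frac{H_1(pz)}{H_1(z)}=\frac{pz^2\mu(1/pz)}{\mu(z)}=p^{-N}z^{-2N},
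\]
as well as $H_1(1/z)=-H_1(z)$ and
\begin{equation}\label{refl}
|\bu_0(z),\bu_1(q^{-1/2}z)|=W(z)G^*(z)G_0(1/z).
\end{equation}
All three vectors $\bu_0(z)$, $\bv_0(z)$, $\bu_1(q^{-1/2}z)$ are holomorphic off $\Pi(a)$. So $G_0$ and $H_1$ are holomorphic by Lemma \ref{hol}. The linear relation among these three vectors is (\ref{C1}).

Next we use the identities
\begin{equation}\label{WG}
\mu(z)\,(WG^*)(qz)=\frac{U(z)\,(WG^*)(z)}{U(1/qz)},\qquad
(W_{-1}G^*_{-1})(q^{1/2}z)=\frac{(WG^*)(z)}{q\,U(1/qz)} .
\end{equation}
Since $\bv_{-1}(q^{1/2}z)=(y_0(qz),\mu(z)y_0'(qp^{1/2}z))$, formula (\ref{refl}) at $qz$ and the definition of $H_0$ give
\[
|\bv_{-1}(q^{1/2}z),\bv_0(z)|=\frac{U(z)G_0(1/qz)}{U(1/qz)}WG^*,\qquad
|\bv_{-1}(q^{1/2}z),\bu_0(z)|=\frac{H_0(q^{1/2}z)}{q\,U(1/qz)}WG^* .
\]
The linear relation among $\bu_0(z)$, $\bv_0(z)$, $\bv_{-1}(q^{1/2}z)$ is then (\ref{C2}).\qed

\section{Elliptic Painlev\'e and Garnier equations}\label{s4}

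Consider the following system for nonzero $G_n\in\Theta_p(N-1,pc_n)$ and $H_n\in\cH_p$:
\begin{align}
H_{n+1}(z)H_n(q^{1/2}z)&\equiv q\,U_n(z)G_n(1/z)G_n(1/qz) &&\bmod G_n(z),\label{E1}\\
U_n(z)G_n(1/z)G_{n+1}(q^{-1/2}/z)&\equiv U_n(1/z)G_n(z)G_{n+1}(q^{-1/2}z) &&\bmod H_{n+1}(z).\label{E2}
\end{align}
Its dependent variable is $([G_n],[H_{n+1}])\in X_n$.

This is the system of \cite[section 4]{Y}, with time reversed. Indeed, let $\zeta$ be the spectral variable and $k$ the symmetry parameter used there, and put $z=\zeta/k^{1/2}$. Up to constant factors, the functions $F(\zeta)\vartheta_p(k/\zeta^2)$, $\overline F(\zeta)\vartheta_p(k/q\zeta^2)$, $G$, $\underline G$, $U$ of \cite{Y} are
\[
H_{n+1}(z),\quad H_n(q^{1/2}z),\quad G_n(z),\quad G_{n+1}(q^{-1/2}z),\quad U_n(z).
\]
Here the extra factor $z$ of $U_n$ is absorbed by shifting one zero by $p$, and the parameter constraint of \cite{Y} becomes (\ref{bal}). As noted in \cite{Y}, the case $N=3$ is the elliptic Painlev\'e equation in the form of \cite{NTY}. Its variables $f,g$ are coordinates on $\P(\cH_p)$ and $\P(\Theta_p(2,pc_n))$.

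\begin{thm}\label{eqn}
If the functions (\ref{GH}) are nonzero, they satisfy (\ref{E1}) and (\ref{E2}). For (\ref{E1}) at a given $n$, it is enough that $G_n\ne0$.
\end{thm}

\prf
By (\ref{bal}), both sides of (\ref{E1}) lie in $\Theta_p(4N,p^{-2N}q^{-N})$, and both sides of (\ref{E2}) lie in $\Theta_p(4N,p^{-2N})$.

In (\ref{C1}) and (\ref{C2}), collect $\bu_n(z)$ and $\bv_n(z)$ on one side, and take the determinant of the two vector equations. By (\ref{GH}) and (\ref{WG}), the left side of (\ref{E1}) minus the right side is
\[
G_n(z)\,\frac{|\bu_{n+1}(q^{-1/2}z),\bv_{n-1}(q^{1/2}z)|}{(W_{n-1}G^*_{n-1})(q^{1/2}z)} .
\]
The fraction is holomorphic by Lemma \ref{hol}, applied at level $n-1$ in the variable $q^{1/2}z$.

Next, (\ref{C2}) at level $n+1$ and at the point $q^{-1/2}z$ reads
\begin{multline*}
U_n(z)G_{n+1}(q^{-1/2}/z)\,\bu_{n+1}(q^{-1/2}z)-U_n(1/z)G_{n+1}(q^{-1/2}z)\,\bv_n(z)\\
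=q^{-1/2}H_{n+1}(z)\,\bv_{n+1}(q^{-1/2}z).
\end{multline*}
Take its determinant with (\ref{C1}). We find that the left side of (\ref{E2}) minus the right side is
\[
q^{-1/2}H_{n+1}(z)\,\frac{|\bu_n(z),\bv_{n+1}(q^{-1/2}z)|}{W_n(z)G_n^*(z)} .
\]
Again the fraction is holomorphic by Lemma \ref{hol}.\qed

\head{Remark on uniqueness}
A solution whose points $([G_n],[H_{n+1}])$ are all generic is the only solution with its initial value, up to rescaling each $G_n$ and $H_n$. Indeed, given $G_n$, equation (\ref{E1}) determines each of $H_n,H_{n+1}$ from the other. Equation (\ref{E2}) has the form $A(z)g(z)\equiv A(1/z)g(1/z)$ modulo $H_{n+1}$. Here the unknown $g$ is $G_n(z)$ or $G_{n+1}(q^{-1/2}z)$, and $A(z)$, $A(1/z)$ have no common zero. If $\tilde g$ is a second solution, then $g(z)\tilde g(1/z)-g(1/z)\tilde g(z)$ has degree $2N-2$ and is divisible by $H_{n+1}$, so it vanishes. Thus $\tilde g/g$ is symmetric and elliptic. It has no poles, since $g(z)$ and $g(1/z)$ have no common zero, and so it is constant.

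\section{Determinant formulae}\label{s5}

In this section we solve (\ref{prob}) at one level, and we drop the subscript $n$. Let $P^*$ be generic, and write
\[
G^*(z)={\rm const}\cdot z^{-\ell}\prod_{j=1}^{N-1}\vartheta_q(b_jz),\qquad
\Gamma_b(z)=\prod_{j=1}^{N-1}\Gamma(b_jz)\Gamma(b_j/z).
\]

\head{Contours}
Let $\Sigma$ consist of the zeros of $G^*U^*$ and the zeros and poles of all $\Gamma(a_iz^{\pm1})$ and $\Gamma(b_jz^{\pm1})$. Consider a closed annulus $\Omega$ bounded by disjoint piecewise smooth Jordan curves $\gamma_0$ (inner) and $\gamma_1$ (outer), running counterclockwise around $0$, with $\sigma_i(\gamma_i)=\gamma_i$. It is a fundamental domain for $D$. We call it {\it admissible} if $\Omega\cap\Sigma=\emptyset$.

\begin{lemma}
Admissible annuli exist.
\end{lemma}

\prf
The set $\Sigma$ is closed and discrete in $\C^*$. By independence, a $D$-orbit which meets $\Sigma$ is free and is not contained in $\Sigma$. Start from $1\le|z|\le|p|^{-1/2}$, and perturb the boundary symmetrically so that it avoids $\Sigma$.

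Let $z$ be an interior point with free orbit. Join it to a non-fixed point of $\gamma_i$ by a simple arc in $\Omega$, such that the arc and its $\sigma_i$-image meet $\Sigma$ at most in $z$ and $\sigma_i(z)$. Cut a thin neighbourhood of the arc out of $\Omega$, and attach the $\sigma_i$-image of that neighbourhood. The new annulus has the same symmetries. It contains $\sigma_i(z)$ in place of $z$, and no other new point of $\Sigma$. Finitely many such moves replace each of the finitely many points of $\Omega\cap\Sigma$ by a point outside $\Sigma$.\qed

\head{Boundary problem}
Fix an admissible $\Omega$, and substitute
\begin{equation}\label{yphi}
y(z)=\frac{W(z)}{\Gamma_b(z)}\,\psi(z),\qquad y'(p^{1/2}z)=G^*(z)\Gamma_b(z)\,\varphi(z).
\end{equation}
The functions $z^\ell G^*\Gamma_b$ and $z^{-1}U^*W$ are $\sigma_1$-invariant. Hence the symmetry of $y,y'$ together with $L_2^*,L_3^*$ is equivalent to
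\begin{align}
\psi(1/z)&=\psi(z),&\varphi(z)-\varphi(1/z)&=w_0(z)\psi(z),\label{J0}\\
\varphi(1/pz)&=(pz^2)^{-\ell}\varphi(z),&\psi(z)-(pz^2)^{-\ell-1}\psi(1/pz)&=w_1(z)\varphi(z),\label{J1}
\end{align}
where
\begin{equation}\label{weights}
w_0(z)=\frac{H^*(z)W(z)}{G^*(z)G^*(1/z)\Gamma_b(z)^2},\qquad
w_1(z)=\frac{K^*(p^{1/2}z)G^*(z)\Gamma_b(z)^2}{G^*(1/pz)U^*(z)W(z)} .
\end{equation}
Up to monomials, these weights are products and quotients of elliptic Gamma functions. The weight $w_i$ is holomorphic near $\gamma_i$, and
\begin{equation}\label{wsym}
w_0(1/z)=-w_0(z),\qquad w_1(1/pz)=-(pz^2)^{2\ell+1}w_1(z).
\end{equation}
The {\it boundary problem} asks for $\varphi,\psi$, holomorphic near $\Omega$, which satisfy (\ref{J0}) near $\gamma_0$ and (\ref{J1}) near $\gamma_1$. By (\ref{wsym}) both relations are involutive. So they continue any solution meromorphically to $\C^*$, and each point is reached in finitely many explicit steps.

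\begin{lemma}\label{reg}
Formula (\ref{yphi}) is a bijection from the solutions of the boundary problem onto $S(P^*)$.
\end{lemma}

\prf
A regular solution gives $\varphi,\psi$ holomorphic near $\Omega$, because $\Omega$ avoids $\Sigma$. Conversely, suppose that $\bu(z)=(y(z),y'(p^{1/2}z))$ is holomorphic on $\Omega$. Regard a $D$-orbit as a path with edges $z\sim1/z$ and $z\sim1/pz$. We pass from $\bu(z)$ to $\bu(1/z)$ and $\bu(1/pz)$ by
\[
\begin{gathered}
y'(p^{1/2}/z)=\frac{G^*(1/z)y'(p^{1/2}z)-H^*(z)y(z)}{G^*(z)},\\
y(1/pz)=\frac{U^*(z)G^*(1/pz)y(z)-K^*(p^{1/2}z)y'(p^{1/2}z)}{U^*(1/pz)G^*(z)},
\end{gathered}
\]
the other component being unchanged in each case. An orbit contains at most one zero of $G^*U^*$. If it contains none, holomorphy spreads from $\Omega$ to the whole orbit.

Suppose that the orbit contains a zero $\zeta$ of $G^*$. This zero is simple, and $\zeta\notin\Omega$. Holomorphy spreads to $\zeta$ through one of its two neighbours, so one of the two numerators vanishes at $\zeta$. By the dual of (\ref{datum}), the numerators at $\zeta$ are proportional nonzero linear forms in $\bu(\zeta)$. Hence both vanish, and holomorphy passes through $\zeta$.

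Suppose finally that the orbit contains $\eta=q^k/a_i$. Split it into the half-lines
\[
O_-=\{(\eta p^j)^{\pm1}:j\le0\},\qquad O_+=\{(\eta p^j)^{\pm1}:j\ge1\}.
\]
The only step that can create a pole goes from $1/p\eta\in O_+$ to $\eta\in O_-$. If $k\ge1$, then $O_+$ consists of zeros of $W$. So $\Omega$ meets $O_-$, and there are no poles. If $k\le0$, then $O_-\subset\Pi(a)$. So $\Omega$ meets $O_+$, and poles occur only in $O_-$. Moreover $y'(p^{1/2}z)$ is $\sigma_1$-invariant, and hence holomorphic at $\eta$. The remaining poles are those that regularity allows.\qed

\head{The series}
Put
\[
[z,s]=z^{-1}\vartheta_p(zs)\vartheta_p(z/s),\qquad
\omega(s)=\prod_{j\ge1}(1-p^j)^2\cdot\vartheta_p(s^2)\frac{ds}{s^2}.
\]
The bracket is antisymmetric in its two arguments and is a section of $\cO(1)$ in each. Also ${\rm Res}_{s=z}\,\omega(s)/[z,s]=1$. Define measures
\[
d\nu_0=-\frac{w_0\,\omega}{4\pi\sqrt{-1}}\ \text{ on }\gamma_0,\qquad
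d\nu_1=\frac{w_1\,\omega}{4\pi\sqrt{-1}}\ \text{ on }\gamma_1 .
\]
For $m\in\Z$ and a function $f$, set
\begin{equation}\label{tau}
\tau_m(f)=\sum_{\substack{j,k\ge0\\k-j=m}}\frac1{j!\,k!}\int_{\gamma_0^j\times\gamma_1^k}
\frac{\prod_{i<i'}[s_i,s_{i'}]^2\prod_{i<i'}[t_i,t_{i'}]^2}{\prod_{i,i'}[s_i,t_{i'}]^2}
\prod_{i=1}^j\frac{d\nu_0(s_i)}{f(s_i)}\prod_{i=1}^kf(t_i)\,d\nu_1(t_i).
\end{equation}

\begin{thm}\label{det}
(i) For $z$ in the interior of $\Omega$, the series
\begin{equation}\label{series}
\varphi(z)=\tau_\ell\big([z,\cdot\,]\big),\qquad \psi(z)=\tau_{\ell+1}\big(1/[z,\cdot\,]\big)
\end{equation}
converge absolutely and define a solution of the boundary problem.

(ii) Let $\ell=0$. For $z_0$ in the interior of $\Omega$ we have $\varphi(z_0)=\det(1-\cK)$, where $\cK$ acts on continuous functions on $\gamma_1$ by
\[
(\cK f)(t)=\int_{\gamma_0}\!\int_{\gamma_1}\frac{[t,z_0]}{[t,s][s,z_0][s,t']}\,f(t')\,d\nu_1(t')\,d\nu_0(s).
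\]
The solution (\ref{series}) is nonzero if and only if $\dim S(P^*)=1$.
\end{thm}

\prf
{\it Convergence}. Fix $z_1$ in the interior of $\Omega$. By the addition formula, $[s,t]=[s,z_1][t,z_1](\chi(s)-\chi(t))$ for a coordinate $\chi$ on $\P^1$ with its pole at $z_1$. The images of $\gamma_0$ and $\gamma_1$ in $\P^1$ are disjoint. So the first factor of the integrand is the square of a Cauchy--Vandermonde determinant of size $r=\max(j,k)$ with bounded entries, times a factor at most $C^r$. By Hadamard's inequality, the $(j,k)$ term is at most $C_1^rr^r/(j!\,k!)$. As $k-j$ is fixed, the series converge locally uniformly.

{\it The relations}. The series for $\varphi$ is holomorphic between $\gamma_0$ and $\sigma_1(\gamma_0)$, and it satisfies the first relation of (\ref{J1}). The series for $\psi$ is holomorphic between $\sigma_0(\gamma_1)$ and $\gamma_1$, and it is symmetric.

Let $z\in\Omega$ be close to $\gamma_0$. In $\varphi(z)$, move all the $s$-contours outward past $z$. Taking the residue at $s_j=z$ turns the insertion $\prod[z,t_i]/\prod[z,s_i]$ into its reciprocal in the remaining variables. In particular no further pole at $s_i=z$ is left. The $j$ equal residues change $1/j!$ into $1/(j-1)!$, and we get
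\[
\varphi=\varphi^\circ+\tfrac12w_0\psi ,
\]
where $\varphi^\circ$ is the series over the displaced contours. It is holomorphic and symmetric near $\gamma_0$. This continues $\varphi$ across $\gamma_0$, and (\ref{wsym}) gives (\ref{J0}).

In the same way, moving the $t$-contours inward gives $\psi=\psi^\circ+\frac12w_1\varphi$ near $\gamma_1$. Here
\[
\psi^\circ(1/pz)=(pz^2)^{\ell+1}\psi^\circ(z),\qquad (w_1\varphi)(1/pz)=-(pz^2)^{\ell+1}(w_1\varphi)(z).
\]
This proves (\ref{J1}), and hence (i).

{\it The determinant}. Let $\ell=0$. Fredholm's expansion and the Cauchy--Binet formula give
\[
\det(1-\cK)=\sum_{k\ge0}\frac1{k!^2}\int\det\Big(\frac1{[s_i,t_{i'}]}\Big)^2\prod_{i=1}^k\frac{[z_0,t_i]}{[z_0,s_i]}\,d\nu_0(s_i)\,d\nu_1(t_i).
\]
By Cauchy's determinant this is $\varphi(z_0)$. Next, every solution $(\varphi_1,\psi_1)$ of the boundary problem satisfies
\begin{equation}\label{inteq}
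\psi_1(z)=\int_{\gamma_1}\frac{\varphi_1(t)\,d\nu_1(t)}{[z,t]},\qquad
\varphi_1(z)=\varphi_1(z_0)+\int_{\gamma_0}\frac{[z,z_0]\,\psi_1(s)\,d\nu_0(s)}{[z,s][s,z_0]} .
\end{equation}
Indeed, by the residue calculation above, the integrals have the same jumps as $\psi_1$ and $\varphi_1$. The differences are therefore holomorphic sections of $\cO(-1)$ and $\cO$. Conversely, by the same calculation, a function $f=\cK f$ defines through (\ref{inteq}) a solution with $\varphi_1|_{\gamma_1}=f$ and $\varphi_1(z_0)=0$. By Fredholm's theorem, $\varphi(z_0)\ne0$ if and only if the linear form $(\varphi_1,\psi_1)\mapsto\varphi_1(z_0)$ is injective on solutions.

By (\ref{inteq}), a nonzero solution has $\varphi_1\ne0$. So if (\ref{series}) is nonzero, the solution space has dimension one. If it has dimension one, choose $z_0$ at which its generator $\varphi_1$ does not vanish. Then $\varphi(z_0)\ne0$.\qed

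\head{Remark on hypergeometric solutions}
If one of the weights vanishes identically, which genericity excludes, at most one term of (\ref{tau}) survives. It is an elliptic Selberg integral of the type that gives the hypergeometric solutions in \cite{R1}. The presence of both weights is what removes the restriction on the parameters.

\section{Lax formalism and the general solution}\label{s6}

Let $x^*\in X^*$ be generic. Suppose that $S(P_0^*)$ and $S(P^*_1)$ have dimension one, and that their generators give $G_0\ne0$ and $H_1\ne0$. Then we put
\[
\Phi(x^*)=([G_0],[H_1])\in X .
\]
By Theorem \ref{det}, this point is computed from (\ref{GH}), (\ref{yphi}) and (\ref{series}) with $\ell=0$. Exchanging $p$ and $q$ gives a partially defined map $\Phi^*$ from $X$ to $X^*$.

\begin{thm}\label{main}
Let $N\ge3$, and let $(a,c)$ satisfy (\ref{bal}) and (\ref{nonres}). The maps $\Phi$ and $\Phi^*$ are mutually inverse bijections between subsets of full measure in $X^*$ and $X$.

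For almost every $x\in X$, the solution of (\ref{E1}), (\ref{E2}) with $([G_0],[H_1])=x$ exists for all $n\in\Z$, is unique up to rescaling, and is given as follows. Let $P^*$ represent $\Phi^*(x)$. Define $(y_n,y_n')$ by (\ref{yphi}) and (\ref{series}) for the shifted datum $P_n^*$, written with $\ell=0$. Then $G_n$ and $H_n$ are the determinants (\ref{GH}).
\end{thm}

The main point is that $\Phi$ is defined almost everywhere and is non-degenerate. To show this we use a Lax matrix, which exists whatever the dimension of $S(P^*_m)$ may be.

\head{The Lax matrix}
Let $x^*$ be generic, and let $m=0,1$. The relations (\ref{J0}), (\ref{J1}) reduce to the identity at the fixed points of $\sigma_0,\sigma_1$. So the local solutions of the boundary problem for $P_m^*$ form a holomorphic vector bundle $V_m$ of rank two on $\P^1$. By Lemma \ref{reg}, $H^0(V_m)=S(P_m^*)$. The function $R=\psi\tilde\varphi-\varphi\tilde\psi$ of Lemma \ref{bracket} identifies $\det V_m$ with $\cO(-1)$. By Grothendieck's theorem,
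\[
V_m\cong\cO(j_m)\oplus\cO(-1-j_m),\qquad j_m\ge0,\qquad \dim S(P^*_m)=j_m+1 .
\]
Choose $\epsilon_m\in H^0(V_m(-j_m))$ and $\epsilon'_m\in H^0(V_m(j_m+1))$ with $R(\epsilon_m,\epsilon_m')=1$. The freedom in this frame is
\begin{equation}\label{frame}
(\epsilon_m,\epsilon_m')\mapsto(\lambda_m\epsilon_m,\ \lambda_m^{-1}\epsilon_m'+h_m\epsilon_m),\qquad \lambda_m\in\C^*,\quad h_m\in H^0(\cO(2j_m+1)).
\end{equation}

A section of $V_m(i)$ is a symmetric meromorphic solution multiplied by a meromorphic section $h$ of $\cO(i)$. We attach to it the vector $h(z)\bu_0(z)$ if $m=0$, and $h(q^{1/2}z)\bv_0(z)$ if $m=1$. The proof of Lemma \ref{reg} shows that these vectors have the same restrictions on poles as in the regular case. Let $M_m$ be the matrix whose rows are the vectors of $\epsilon_m$ and $\epsilon_m'$. Then
\[
\det M_0=WG^*,\qquad \det M_1=\mu(z)(W_1G_1^*)(q^{1/2}z)=q^{1/2}UWG^* .
\]
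Hence
\begin{equation}\label{B}
B=(B_{rs})=M_1M_0^{-1}\quad\text{satisfies}\quad\det B=q^{1/2}U .
\end{equation}

Up to sign, each $B_{rs}$ is a determinant like $G_0$ in (\ref{GH}), formed from a section of $V_0(i)$ and a section of $V_1(i')$. As in Proposition \ref{cont}, it is a $p$-theta function, with multiplier $pcz^{1-N}(pz^2)^{-i}(pqz^2)^{-i'}$. In particular
\[
d:=\deg B_{12}=N-1-2j_0-2j_1,\quad \deg B_{11}=d+4j_0+2,\quad \deg B_{22}=d+4j_1+2 .
\]
No entry of $B$ is zero. Otherwise some entry would divide $U$, and so be a monomial times $\prod_{i\in I}\vartheta_p(a_iz)$ with $|I|\equiv N+1 \bmod 2$. Comparing multipliers would contradict (\ref{nonres}).

\begin{lemma}\label{inj}
If two generic points $x^*,\tilde x^*$ have the same $(j_0,j_1)$ and, for some choice of frames, the same matrix $B$, then $x^*=\tilde x^*$.
\end{lemma}

\prf
Let $Y,Y'$ be the columns of $M_0$, and $\tilde Y,\tilde Y'$ those of $\tilde M_0$. The vectors $Y,\tilde Y$ are symmetric and holomorphic off $\Pi(a)$. The vectors $BY,B\tilde Y$ are invariant under $z\mapsto1/qz$, and so is $z^{-1}UW$. By (\ref{B}), the function $Q=|Y,\tilde Y|/W$ is therefore symmetric and satisfies $Q(qz)=qz^2Q(z)$. By the dual of Lemma \ref{hol} it is a theta function of degree $-2$, so $Q=0$. Thus $\tilde Y=rY$, where $r$ is symmetric and $q$-periodic.

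If $G^*(z)\ne0$, the orbit $zq^\Z$ contains a point where $|Y,Y'|=WG^*$ is finite and nonzero. There $Y\ne0$, and so $r$ is finite. If $G^*(z)=0$, we argue at $1/z$ instead. Hence $r$ has no poles and is constant.

In the second columns of $M_0$ and $M_1$, multiply the entry that comes from a section of $V_m(i)$ by $z^{-i}$. Then $Y'$ becomes a symmetric function of $z'=p^{1/2}z$, holomorphic for $z'\notin\Pi(p^{1/2}a)$, and $\mu^{-1}BY'$ becomes invariant under $z'\mapsto1/qz'$. The matrix relating these two vectors has determinant $q^{1/2}\mu^{-2}U={\rm const}\cdot\hat U(z')$. The same argument, with $1/pz$ in place of $1/z$, shows that $\tilde Y'$ is a constant multiple of $Y'$.

Now $\det M_0=WG^*$ gives $[\tilde G^*]=[G^*]$, and then $L_2^*$ gives $[\tilde H^*]=[H^*]$.\qed

\begin{prop}\label{dom}
For almost every $x^*\in X^*$, the point $\Phi(x^*)$ is defined and generic. The preimage under $\Phi$ of a null set is a null set.
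\end{prop}

\prf
{\it Holomorphic dependence}. Near a generic point, the $b_j$ and $K^*$ depend holomorphically on $x^*$, and fixed annuli remain admissible. So $V_0$ and $V_1$ form holomorphic families of bundles. By Grauert's semicontinuity and base change theorems, outside a proper analytic subset $j_0,j_1$ are constant and the frames can be chosen locally holomorphic in $x^*$. Each $B_{rs}$ is determined by its values at finitely many points in general position. These values come from values on the annuli by finitely many applications of (\ref{J0}), (\ref{J1}).

Thus almost all of $X^*$ is covered by countably many balls on which $(j_0,j_1)$ is constant and $B$ extends from the generic points to a holomorphic function of $x^*$. We work in one such ball. We shall use the following consequence of the rank theorem and Fubini's theorem: a holomorphic map which is injective off a null set is an immersion somewhere.

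{\it Dimension count}. Let $\beta$ be the class of $B_{11}$ modulo $B_{12}h_0(z)$, and $\beta'$ the class of $B_{22}$ modulo $B_{12}h_1(q^{1/2}z)$, with $h_m$ as in (\ref{frame}). Since no entry of $B$ can vanish in any frame, $\beta\neq0$. For a fixed $B_{12}$, the pair $(\beta,\beta')$ determines $B$ up to (\ref{frame}), and the changes of frame that preserve $B_{12}$ act by $(t\beta,t^{-1}\beta')$, $t\in\C^*$.

The pair satisfies $B_{11}B_{22}\equiv q^{1/2}U \pmod{B_{12}}$. Now $U$ has simple zeros. So at a zero of $B_{12}$ of order $\nu$, either one of $B_{11},B_{22}$ is a unit and determines the other to order $\nu$, or $\nu=1$ and both vanish. Hence the residues of $(B_{11},B_{22})$ modulo $B_{12}$ lie in a variety of dimension at most $d$. Given these residues, $\beta$ has $(4j_0+2)-(2j_0+2)=2j_0$ further parameters, and $\beta'$ has $2j_1$. So for fixed $B_{12}$ the pair $(\beta,\beta')$ lies in a variety of dimension at most
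\[
d+2j_0+2j_1=N-1 .
\]

Let $\rho$ be the maximal rank of the map $x^*\mapsto[B_{12}]$. Where the rank is $\rho$, choose a local fibre on which almost all points are generic. It has dimension $2N-4-\rho$. Normalize the frames so that $B_{12}$ is constant on it. By Lemma \ref{inj} and $\beta\ne0$, the map $(x^*,t)\mapsto(t\beta,t^{-1}\beta')$ is injective off a null set. Hence $2N-3-\rho\le N-1$, that is, $\rho\ge N-2\ge1$. On the other hand $\rho\le\max(d-1,0)$. It follows that $d=N-1$, $j_0=j_1=0$ and $\rho=N-2$.

{\it Conclusion}. Now $\epsilon_m$ spans $S(P_m^*)$, and $B_{12}=G_0$. Since $x^*\mapsto[G_0]$ has maximal rank almost everywhere, the independence condition holds for $G_0$ for almost every $x^*$. By (\ref{E1}), $H_1$ then has no common zero with $G_0$. So $\Phi(x^*)$ is defined and generic.

The $(1,1)$ entry of $M_1=BM_0$ reads $y_1(q^{1/2}z)=B_{11}y_0+G_0\cdot(\text{a symmetric function})$. Here $y_0\ne0$, because $y_0=0$ would force $y_0'=0$ by $L_3^*$. Hence (\ref{C1}) gives
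\[
H_1(z)=G_0(1/z)B_{11}(z)-G_0(z)B_{11}(1/z).
\]
So $\Phi$ is holomorphic where $H_1\neq0$. A generic value $\Phi(x^*)$ determines $B_{11}$ modulo $G_0$ up to a scalar, and therefore determines $B$ up to (\ref{frame}). By Lemma \ref{inj}, $\Phi$ is injective off a null set. Its Jacobian is thus not identically zero on the ball, and the last assertion follows.\qed

\noindent\underline{\it Proof of Theorem \ref{main}}.
By Proposition \ref{dom} and its dual, for almost every $x^*$ the point $\Phi(x^*)$ is generic and lies in the domain of $\Phi^*$. It is represented by the datum $P=(G_0,H_1,q^{-1}H_0)$. By Proposition \ref{cont},
\[
(y_0,y_1)\in S(P),\qquad (y_0',y_1')\in S(\hat P).
\]
These elements are nonzero because $G_0\ne0$, so they span the two spaces. The numerator of $G_0$ in (\ref{GH}) is
\[
\mu(z)\,y_0(z)\,y_1'(p^{1/2}q^{1/2}z)-y_0'(p^{1/2}z)\,y_1(q^{1/2}z)=W(z)G_0(z)G^*(z).
\]
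This expression is unchanged when we exchange $p$ with $q$ and $y_1$ with $y_0'$. So the dual of the first formula in (\ref{GH}), applied to $P$, returns $G^*$. The first component of the dual of (\ref{C1}), compared with $L_2^*$, then shows that the dual of the second formula returns $H^*$. Hence $\Phi^*(\Phi(x^*))=x^*$ almost everywhere. Dually, $\Phi(\Phi^*(x))=x$ almost everywhere.

The shift $X^*\to X_n^*$ is an isomorphism, and Proposition \ref{dom} holds at every level. So for almost every $x^*$, all the spaces $S(P_n^*)$ have dimension one and all the points $([G_n],[H_{n+1}])$ are generic. By the dual of Proposition \ref{dom}, the point $x^*=\Phi^*(x)$ has this property for almost every $x$. By Lemma \ref{reg} and Theorem \ref{det}, the series (\ref{series}) with $\ell=0$ give a generator of each $S(P^*_n)$. Theorem \ref{eqn} shows that (\ref{GH}) solves (\ref{E1}), (\ref{E2}), and its initial value is $\Phi(\Phi^*(x))=x$. Uniqueness was shown in section \ref{s4}.\qed

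In other words, $\Phi^*$ conjugates the time evolution to the dual of the shift (\ref{shift}), which is linear. The same series also solve the Lax equations (\ref{C1}), (\ref{C2}). Finally, $P^*$ plays the role of the monodromy of these equations, which gives the system of \cite{Y} an explicit isomonodromic interpretation.

\end{document}
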